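\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\CC{\mathcal{C}}
\def\cp{\mathrm{cp}}
\def\Enc{\mathrm{Enc}}
\def\Dec{\mathrm{Dec}}
\newcommand\ip[1]{\langle #1\rangle}

\begin{document}

\title{Non-malleability of the inner product in constant dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Aggarwal, Dodis and Lovett made two conjectures on tampering separately with the two arguments of the inner product on $\F_p^n$. The first says that, up to an error of $p^{-\Omega(n)}$, the tampered value is a random affine function of the original one. The second, a consequence of the first, says that the resulting non-malleable code works in constant dimension, and so has constant rate. We show that the first conjecture is false and that the second is true. We also show that the correct error in the first is $\min(p,n)^{-\Theta(n)}$ when $n \ge \log^2 p$.
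\end{abstract}

\section{Introduction}

A secret $u \in \F_p$ can be stored as two random vectors $X,Y \in \F_p^n$ with $\ip{X,Y}=u$. Suppose that one adversary replaces $X$ by $f(X)$, and another replaces $Y$ by $g(Y)$. They can multiply the secret by a constant, or overwrite it. Aggarwal, Dodis and Lovett~\cite{ADL} showed by additive combinatorics that in high dimension they can do little else. This gave the first efficient non-malleable code for long messages in the split-state model.

The rate of the code is of order $1/n$, so one wants $n$ to be small. Two conjectures were made in~\cite{ADL} in this direction, one about the distribution of the tampered inner product and one about the code. We settle both.

Throughout, $p$ is a prime, $\F=\F_p$, and logarithms are in base $2$. Two distributions are \emph{$\delta$-close} if their statistical distance is at most $\delta$.

\subsection{Tampering with an inner product}

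For $f,g:\F^n \to \F^n$, let $\phi_{f,g}$ be the distribution of
$$
(U,V)=\big(\ip{X,Y},\ip{f(X),g(Y)}\big),
$$
where $X,Y \in \F^n$ are independent and uniform. A distribution on $\F^2$ is \emph{affine} if it is uniform on a line $\{(u,au+b): u \in \F\}$. Let $\D$ be the convex hull of the affine distributions. Let $\epsilon(p,n)$ be the largest statistical distance of $\phi_{f,g}$ from $\D$, over all $f$ and $g$.

It was proved in~\cite{ADL} that $\epsilon(p,n) \le 2^{-cn^{1/6}}$ for $n \ge C\log^6 p$. The best bound we know of that is uniform in $p$ is due to Aggarwal and Bri\"et.

\begin{thm}[\cite{AB}]\label{thm:ab}
There are $c,C>0$ such that $\epsilon(p,n) \le 2^{-cn^{1/4}}$ whenever $n \ge C \log^4 p$.
\end{thm}

Both proofs rest on the Bogolyubov-Ruzsa lemma of Sanders~\cite{Sanders}. The polynomial Freiman-Ruzsa conjecture has since been proved for bounded torsion~\cite{GGMT}. Its exponent there is $O(p^3)$, which does not help in the application to codes, where $p$ is exponential in the length of the message. The following much stronger bound was conjectured.

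\begin{conj}[Affine tampering conjecture~\cite{ADL}]\label{conj:affine}
There are $c,C>0$ such that $\epsilon(p,n) \le p^{-cn}$ for all primes $p$ and all $n \ge C$.
\end{conj}

This is false. In no fixed dimension does the error even tend to zero as $p$ grows.

\begin{thm}\label{thm:lower}
For every prime $p$ and every $n \ge 1$,
$$
\epsilon(p,n) \ge \max\left\{\tfrac12\, p^{-n},\ \tfrac13 (24n)^{-2n}\right\}.
$$
\end{thm}

We complement this by an upper bound, which improves both the range and the error in Theorem~\ref{thm:ab}.

\begin{thm}\label{thm:upper}
There are $c,C>0$ such that whenever $n \ge C\log p$,
$$
\epsilon(p,n) \le \min\left(p,\frac{n}{\log p}\right)^{-cn}.
$$
\end{thm}

Together they give $\epsilon(p,n)=\min(p,n)^{-\Theta(n)}$ for all sufficiently large $n$ and all $p$ with $\log^2 p \le n$. We do not determine the order of $\epsilon(p,n)$ for larger $p$. What we show for all $p$ is that the conjectured error is correct once a single further type of behavior is allowed.

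\begin{dfn}[Spread distributions]
A distribution on $\F^2$ is \emph{$\eta$-spread} if it gives every point probability at most $p^{\eta-2}$. Let $\D_\eta$ be the convex hull of the affine and the $\eta$-spread distributions.
\end{dfn}

\begin{thm}\label{thm:main}
For every $0<\eta \le 1$ there is $c>0$ such that the following holds. For all primes $p$, all $n \ge 1/c$ and all $f,g:\F^n \to \F^n$, the distribution $\phi_{f,g}$ is $p^{-cn}$-close to $\D_\eta$.
\end{thm}

\subsection{Non-malleable codes}

Non-malleable codes were introduced by Dziembowski, Pietrzak and Wichs~\cite{DPW}.

\begin{dfn}[Split-state non-malleable code]
Let $\Enc$ be a randomized map from $\{0,1\}^k$ to pairs $(X,Y)$, and let $\Dec$ map pairs to $\{0,1\}^k \cup \{\bot\}$, with $\Dec(\Enc(m))=m$ always. The code is \emph{non-malleable with error $\delta$} if for all functions $f,g$ there is a distribution on $\{0,1\}^k \cup \{\bot,\mathrm{same}\}$ with the following property. For every message $m$, this distribution, with ``same'' replaced by $m$, is $\delta$-close to that of $\Dec(f(X),g(Y))$ for $(X,Y)=\Enc(m)$.
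\end{dfn}

Call $S \subset \F \setminus \{0\}$ \emph{affine-evasive} if $|S \cap (aS+b)| \le 2$ for all $(a,b) \ne (1,0)$. Partition such a set into classes $S_m$, one for each message. The \emph{inner product code} of~\cite{ADL} encodes $m$ by choosing $u \in S_m$ uniformly, and then a uniform pair $(X,Y) \in \F^n \times \F^n$ with $\ip{X,Y}=u$. The decoder outputs the class of the inner product, or $\bot$ if it is not in $S$.

Aggarwal~\cite{Agg} constructed affine-evasive sets of size $p^{\Omega(1)}$, so one may take $\log p=O(k)$. Theorem~\ref{thm:ab} then gives codewords of length $O(k^5)$. The following would follow from Conjecture~\ref{conj:affine}; see also the discussion in~\cite{AB}.

\begin{conj}[Constant rate conjecture~\cite{ADL}]\label{conj:code}
The inner product code is non-malleable for a constant $n$ independent of $p$. In particular, it encodes $k$ bits into $O(k)$ bits.
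\end{conj}

A spread component almost always decodes to $\bot$. Hence Theorem~\ref{thm:main} can take the place of Conjecture~\ref{conj:affine}.

\begin{thm}\label{thm:code}
There is an absolute constant $n_0$ such that for all $p$ and all $n \ge n_0$, the inner product code is non-malleable with error at most
$$
\frac{2}{\min_m |S_m|}+\frac{|S|}{\sqrt p}+\frac{3}{p^2}.
$$
For every $k$ this gives a code with $k$-bit messages, $O(k)$-bit codewords and error $3 \cdot 2^{-k}$. Given $p$, encoding and decoding take $O(1)$ arithmetic operations on $O(k)$-bit numbers.
\end{thm}

Constant rate has been reached by other, considerably more involved, constructions. These include the code of Aggarwal and Obremski~\cite{AO}, the code of rate $1/3$ in~\cite{AKOOS}, and the code of Li~\cite{Li}, which has exponentially small error. We have not optimized $n_0$, and our rate is smaller than $1/3$. What is new in Theorem~\ref{thm:code} is that a single inner product suffices.

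\medskip

Our first step resembles an idea of Lovett~\cite{Lovett}. To deduce the polynomial Freiman-Ruzsa conjecture from an inverse theorem for $U^3$, he lifted a vector-valued map $f$ to the scalar function $F(x,z)=\ip{f(x),z}$. Averaging over $z$ translates correlations of $F$ with bilinear forms into additive relations among the values of $f$. The tampered inner product is exactly $F(X,g(Y))$, and a similar translation applies to it.

The proof in~\cite{ADL} also passes from bias to additive structure, and we follow it in cutting the domain into pieces. It then looks for a piece on which $f$ is linear, which requires a Freiman-type theorem. We never look for one. Instead we apply the translation to all multiples of the two inner products at once. This shows that certain elements of the ring $\F \times \F$ nearly preserve a piece of the graph of $f$. Non-affine behavior would let us generate a zero divisor from them, and a zero divisor cannot nearly preserve the graph of a function with many values.

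Theorems~\ref{thm:upper} and~\ref{thm:main} are proved in Section~\ref{sec:upper}, Theorem~\ref{thm:lower} in Section~\ref{sec:lower}, and Theorem~\ref{thm:code} in Section~\ref{sec:code}.

\section{Deducing the upper bounds from additive structure in the graph of $f$}\label{sec:upper}

Fix $f$ and $g$. Let $G=\F^n \times \F^n$, and let $\Gamma=\{(x,f(x)): x \in \F^n\} \subset G$. The ring $R=\F \times \F$ acts on $G$ by $(s,t)(x,x')=(sx,tx')$. We identify $a \in \F$ with $(a,a) \in R$, and call such elements \emph{scalars}. A \emph{zero divisor} is a nonzero element with a zero coordinate, and all other nonzero elements are units. A \emph{line} in $R$ is a one-dimensional $\F$-subspace. Two units lie on a common line iff their ratio is a scalar.

Write $e(u)=\exp(2\pi i u/p)$. For a distribution $\nu$ on $\F^2$ and $\theta=(s,t) \in R$, let $\hat\nu(\theta)=\sum_{u,v} \nu(u,v)e(su+tv)$. For a nonempty $A \subset \Gamma$ and $y \in \F^n$, let $\nu_{A,y}$ be the distribution of $(\ip{x,y},\ip{f(x),g(y)})$, where $(x,f(x))$ is uniform in $A$.

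We use a parameter $L$, and put $M=L^{2C_1}$, where $C_1 \ge 1$ is the absolute constant of Lemma~\ref{lem:group} below. We will choose $L$ so that
\begin{equation}\label{eq:standing}
p^6 \le L, \qquad M^{20} \le p^n.
\end{equation}
The set of \emph{large frequencies} is
$$
\Theta_A(y)=\{\theta \in R \setminus \{0\}: |\hat\nu_{A,y}(\theta)| \ge 1/L\}.
$$
The proof has five steps.
\begin{enumerate}
\item Translate large frequencies into additive relations in $A$, and identify the patterns of large frequencies that are harmless.
\item Pass to a piece $A$ that is dense in a translate of an approximate group $H$.
\item Show that ratios of large frequencies nearly preserve $H$, and that zero divisors do not.
\item Show that any other pattern of large frequencies would generate a zero divisor.
\item Partition almost all of $\Gamma$ into such pieces.
\end{enumerate}

We need two standard results. A \emph{$K$-approximate group} is a finite set $H=-H$ containing $0$, such that $H+H$ is covered by at most $K$ translates of $H$. The \emph{energy} $E(S)$ of a set $S$ is the number of solutions of $a+b=c+d$ in $S$.

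\begin{fact}[{\cite[Sections 2.4 and 2.5]{TV}}]\label{fact:tools}
Let $S,B$ be finite nonempty subsets of an abelian group.
\begin{enumerate}
\item (Ruzsa covering.) If $|S+B| \le K|S|$, then $B$ is covered by at most $K$ translates of $S-S$.
\item (Balog-Szemer\'edi-Gowers.) If $K \ge 2$ and $E(S) \ge |S|^3/K$, then there are a $K^{O(1)}$-approximate group $H$ with $|H| \le K^{O(1)}|S|$, and an element $z$, such that $|S \cap (z+H)| \ge K^{-O(1)}|S|$. The implied constants are absolute.
\end{enumerate}
\end{fact}

The first lemma is a Fourier computation with $F(x,z)=\ip{f(x),z}$. Write $\cp(Z)=\sum_z \Pr[Z=z]^2$ for the collision probability of $Z$. Note that $\cp(Z) \le \max_z \Pr[Z=z]$.

\begin{lemma}\label{lem:lift}
Let $Z_1,\ldots,Z_k$ be independent and uniform in $A \subset \Gamma$, and let $\theta_1,\ldots,\theta_k \in R$. Then
$$
\cp(\theta_1Z_1+\cdots+\theta_kZ_k) \ge p^{-n}\, \E_y \prod_{i=1}^k |\hat\nu_{A,y}(\theta_i)|^2.
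$$
\end{lemma}

\begin{proof}
Let $\theta_i=(s_i,t_i)$. By orthogonality of characters, the left side equals
$$
p^{-2n} \sum_{y,z \in \F^n} \prod_{i=1}^k \Big|\E_{(x,f(x)) \in A}\, e\big(s_i\ip{x,y}+t_iF(x,z)\big)\Big|^2.
$$
All terms are nonnegative. Keep only those with $z=g(y)$.
\end{proof}

Call $A \subset \Gamma$ \emph{thin} if $f$ takes each value at most $p^{n/2}$ times on $A$. Subsets of thin sets are thin. We first deal with large frequencies that are zero divisors.

\begin{lemma}\label{lem:units}
Let $A \subset \Gamma$.
\begin{enumerate}
\item If $|A| \ge p^{n/2}$, then for all but a $1/L$ fraction of $y$, the set $\Theta_A(y)$ contains no element $(s,0)$.
\item If $A$ is thin and $|A| \ge p^n/M$, then for all but a $2/L$ fraction of $y$, the set $\Theta_A(y)$ either lies in the line $\{0\} \times \F$ or consists of units.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s \ne 0$ we have $\E_y |\hat\nu_{A,y}(s,0)|^2=1/|A|$, since distinct points of $A$ have distinct first coordinates. By Markov's inequality and a union bound over $s$, the exceptional fraction in the first part is at most $pL^2p^{-n/2}$. This is at most $1/L$ by~\eqref{eq:standing}.

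For the second part, the first part applies. So it suffices to bound by $1/L$ the fraction of $y$ for which $\Theta_A(y)$ contains both a unit $\theta=(s,t)$ and an element $\theta'=(0,t')$. Fix such a pair. If $Z=(x,f(x))$ and $Z'=(x',f(x'))$ are independent and uniform in $A$, then
$$
\theta Z+\theta' Z'=(sx,\ tf(x)+t'f(x'))
$$
determines $x$ and $f(x')$. So it takes each value with probability at most $p^{n/2}/|A|^2 \le M^2p^{-3n/2}$. By Lemma~\ref{lem:lift},
$$
\Pr_y[\theta,\theta' \in \Theta_A(y)] \le L^4M^2p^{-n/2}.
$$
There are at most $p^3$ pairs, and $p^3L^4M^2p^{-n/2} \le 1/L$ by~\eqref{eq:standing}.
\end{proof}

Next we list the harmless patterns.

\begin{lemma}\label{lem:harmless}
Let $\nu$ be a distribution on $\F^2$, and let $\Theta=\{\theta \ne 0: |\hat\nu(\theta)| \ge 1/L\}$. Assume that $\Theta$ contains no element $(s,0)$.
\begin{enumerate}
\item If $\Theta$ lies in a line, then $\nu$ is $(p/L)$-close to $\D$.
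\item If $|\hat\nu(\theta)| \le p^{-2}$ for all $\theta \ne 0$, then $\nu$ is $(p/L)$-close to $\D$.
\item If $|\Theta|<p^{\eta/3}$, then $\nu$ is $(p/L)$-close to $\D_\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|\hat\nu-\hat\nu'| \le 1/L$ everywhere, then $\|\nu-\nu'\|_1 \le p\|\nu-\nu'\|_2 \le p/L$ by the Cauchy-Schwarz inequality and Parseval's identity. In the first two cases we find such a $\nu' \in \D$.

In the first case we may take the line to be $\{(-at,t): t \in \F\}$ for some $a$. Draw $(u,v)$ from $\nu$, draw an independent uniform $u'$, and let $\nu'$ be the distribution of $(u',au'+(v-au))$. Then $\nu' \in \D$, and $\hat\nu'$ equals $\hat\nu$ on the line and vanishes off it.

In the second case let
$$
d_a(b)=\sum_{t \ne 0} \hat\nu(-at,t)e(-tb).
$$
This is real, $|d_a(b)|<1/p$, and $\sum_b d_a(b)=0$. So the numbers $w_{a,b}=p^{-2}+p^{-1}d_a(b)$ are positive and sum to $1$. Let $\nu'$ be the mixture that gives weight $w_{a,b}$ to the line $v=au+b$. Then $p^2\nu'(u,v)=1+\sum_a d_a(v-au)$. This is the Fourier expansion of $p^2\nu$ with the terms $(s,0)$, $s \ne 0$, removed.

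In the third case let $N=|\Theta|$. If $N \le 1$, use the first case. Otherwise Fourier inversion gives $p^2\nu(u,v) \le 1+N+p^2/L \le N+2 \le N^3<p^\eta$, so $\nu$ is $\eta$-spread.
\end{proof}

We now extract an approximate group. It will matter for Theorem~\ref{thm:upper} that very large Fourier coefficients give a better doubling constant. The pigeonholing over iterated convolutions is the one used for the asymmetric Balog-Szemer\'edi-Gowers theorem~\cite[Section 2.6]{TV}.

\begin{lemma}\label{lem:group}
There is an absolute constant $C_1 \ge 1$ for which the following holds. Let $W \subset \Gamma$ with $|W| \ge p^n/L$. Let $J \ge 1$ be an integer, and let $\beta>0$ satisfy $\beta^{2^J} \ge L^{-2}$. Assume that for at least a $1/L$ fraction of $y$ there is a unit $\theta$ with $|\hat\nu_{W,y}(\theta)| \ge \beta$. Then there are a $K$-approximate group $H \subset G$, and a set $A \subset W$ contained in a translate of $H$, such that
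$$
K=(2L^{1/J})^{C_1} \le M, \qquad |A| \ge p^n/M, \qquad |H| \le Mp^n.
$$
\end{lemma}

\begin{proof}
A single unit $\theta$ works for at least a $1/(Lp^2) \ge L^{-2}$ fraction of $y$. Let $\mu_j$ be the distribution of the sum of $2^j$ independent uniform elements of $W$. Multiplication by $\theta$ is a bijection of $G$, so Lemma~\ref{lem:lift} with all $\theta_i=\theta$ gives
$$
\|\mu_J\|_2^2 \ge p^{-n}L^{-2}\beta^{2^{J+1}} \ge p^{-n}L^{-6}.
$$
On the other hand $\|\mu_0\|_2^2 \le Lp^{-n}$. So there is $j<J$ for which $\mu=\mu_j$ satisfies
$$
\|\mu*\mu\|_2^2 \ge \|\mu\|_2^2/K_0, \qquad K_0=2L^{7/J}.
$$
Put $\sigma=\|\mu\|_2^2$. Convolving with a distribution does not increase the $\ell_2$ norm, so $\sigma \ge p^{-n}L^{-6}$.

\begin{claim}\label{clm:weighted}
There are a $K_0^{O(1)}$-approximate group $H$ with $|H| \le K_0^{O(1)}/\sigma$, and an element $z$, such that $\mu(z+H) \ge K_0^{-O(1)}$.
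\end{claim}

Assume the claim for now. Fixing all but one of the $2^j$ summands, we find a translate of $H$ that contains a $K_0^{-O(1)}$ fraction of $W$. Let $A$ be the part of $W$ in this translate. Then $|A| \ge K_0^{-O(1)}p^n/L$ and $|H| \le K_0^{O(1)}L^6p^n$. Since $K_0 \le (2L^{1/J})^7$ and $2L^{1/J} \le L^2$, the lemma holds for a large enough $C_1$.
\end{proof}

The claim is a weighted form of Fact~\ref{fact:tools}. It follows by the truncation argument of Bourgain and Gamburd~\cite{BG}.

\begin{proof}[Proof of Claim~\ref{clm:weighted}]
Let $\lambda=64K_0$ and $S=\{z: \sigma/\lambda \le \mu(z) \le \lambda\sigma\}$, so that $|S| \le \lambda/\sigma$. Write $\mu=\mu'+\mu_++\mu_-$, where the three terms are the restrictions of $\mu$ to $S$, to $\{\mu>\lambda\sigma\}$ and to $\{\mu<\sigma/\lambda\}$. Then $\|\mu_+\|_1 \le 1/\lambda$ and $\|\mu_-\|_2^2 \le \sigma/\lambda$. By Young's inequality,
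$$
\|\mu*\mu-\mu'*\mu'\|_2=\|(\mu_++\mu_-)*(\mu+\mu')\|_2 \le \frac{2\sqrt\sigma}{\lambda}+2\sqrt{\frac{\sigma}{\lambda}} \le \frac12\sqrt{\frac{\sigma}{K_0}}.
$$
Hence $\|\mu'*\mu'\|_2^2 \ge \sigma/(4K_0)$. As $\mu' \le \lambda\sigma \mathbf{1}_S$, we get $E(S) \ge \sigma^{-3}/(4K_0\lambda^4)$. It follows that $E(S) \ge K_0^{-O(1)}|S|^3$, and also that $|S| \ge E(S)^{1/3} \ge K_0^{-O(1)}/\sigma$. Apply the second part of Fact~\ref{fact:tools} to $S$, and use $\mu \ge \sigma/\lambda$ on $S$.
\end{proof}

Let $A,H,K$ be as in Lemma~\ref{lem:group}, and put $\kappa=\log K$. For $r \in R$, define the \emph{cost} $h(r)$ to be the logarithm of the least number of translates of $H$ that cover $rH$. The first part of the next lemma says that elements of small cost behave like a subring. Statements of this kind are familiar from sum-product theory~\cite{BKT,TaoRings}.

\begin{lemma}\label{lem:cost}
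Assume in addition that $A$ is thin.
\begin{enumerate}
\item We have $h(0)=h(1)=0$, and for all $r,r' \in R$,
$$
h(rr') \le h(r)+h(r'), \qquad h(r \pm r') \le h(r)+h(r')+\kappa.
$$
If $r$ is a unit, then $h(r^{-1}) \le h(r)+2\kappa$.
\item Every zero divisor $r$ has $h(r) \ge \frac n2 \log p-4\log M$.
\item For all but a $1/L$ fraction of $y$, all units $\theta,\theta' \in \Theta_A(y)$ satisfy $h(\theta'/\theta) \le 12\log M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $h(0)=h(1)=0$. The set $rr'H$ is covered by $2^{h(r')}$ translates of $rH$, which gives the bound for products. The set $(r \pm r')H \subset rH+r'H$ is covered by $2^{h(r)+h(r')}$ translates of $H+H$, which gives the bound for sums. Also, for every $r$,
\begin{equation}\label{eq:sum}
|H+rH| \le 2^{h(r)}K|H|.
\end{equation}
If $r$ is a unit then $|H|=|rH|$. By Ruzsa covering, $H$ is then covered by at most $2^{h(r)}K$ translates of $rH-rH=r(H+H)$, and hence by at most $2^{h(r)}K^2$ translates of $rH$. Multiplying by $r^{-1}$ gives the bound for inverses.

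For the second part, let $N \ge |A|p^{-n/2}$ be the number of values that $f$ takes on $A$. The elements of $A+rA$ have the form $(x+sx',f(x))$ if $r=(s,0)$, and the form $(x,f(x)+tf(x'))$ if $r=(0,t)$. In both cases $x$ and $x'$ vary independently, so
$$
|A+rA| \ge N|A| \ge p^{3n/2}/M^2.
$$
But $A+rA$ lies in a translate of $H+rH$. By~\eqref{eq:sum}, its size is at most $2^{h(r)}M^2p^n$.

For the third part, call a pair of units \emph{popular} if $\Pr_y[\theta,\theta' \in \Theta_A(y)] \ge L^{-3}$. The fraction of $y$ for which $\Theta_A(y)$ contains an unpopular pair is at most $p^4L^{-3} \le 1/L$. So let $\theta,\theta'$ be popular, and put $r=\theta'/\theta$. For independent uniform $Z,Z' \in A$, Lemma~\ref{lem:lift} gives
$$
\cp(Z+rZ')=\cp(\theta Z+\theta'Z') \ge p^{-n}L^{-7}.
$$
Hence $Z+rZ'$ takes some value $z$ with at least this probability. The set $S=A \cap (z-rA)$ then has size
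$$
|S| \ge |A|^2p^{-n}L^{-7} \ge p^n/M^9.
$$
Since $S$ lies in a translate of $rH$, we have $|S+rH| \le |H+H| \le M^2p^n \le M^{11}|S|$. So $rH$ is covered by at most $M^{11}$ translates of $S-S$. Since $S$ also lies in a translate of $H$, we have $S-S \subset H+H$. Thus $2^{h(r)} \le M^{11}K \le M^{12}$.
\end{proof}

We next give two ways to build a zero divisor from a cheap element that is not a scalar. The first uses binary expansions, as in Bukh's work on sums of dilates~\cite{Bukh}. The second uses an argument of Glibichuk and Konyagin~\cite{GK}, and its cost does not grow with $p$.

\begin{lemma}\label{lem:generate}
Let $\Lambda \ge \kappa$. Let $P \subset R$ be a set of elements of cost at most $\Lambda$, not all of which are scalars.
\begin{enumerate}
\item There is a zero divisor of cost at most $\Lambda+3\kappa\log p$.
\item If $|P| \ge p^\gamma$ with $0<\gamma \le 1$, then there is a zero divisor of cost at most $C_\gamma\Lambda$, where $C_\gamma$ depends only on $\gamma$.
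\end{enumerate}
\end{lemma}

\begin{proof}
We use only the first part of Lemma~\ref{lem:cost}. We have $h(2) \le \kappa$. So for every scalar $a$, both $2a$ and $2a+1$ cost at most $h(a)+2\kappa$. By binary expansion, every scalar costs at most $2\kappa\log p$. If $(s,t) \in P$ with $s \ne t$, then $(s,t)-t=(s-t,0)$ is a zero divisor of cost at most $\Lambda+2\kappa\log p+\kappa$. This proves the first part.

For the second part, let $\ell=\lceil \log(1/\gamma) \rceil+1$ and $R_j=\{r \in R: h(r) \le 12^j\Lambda\}$. Suppose that $R_{\ell+1}$ contains no zero divisor. We will reach a contradiction, which proves the lemma with $C_\gamma=12^{\ell+1}$.

The difference of two distinct elements of $R_\ell$ lies in $R_{\ell+1}$, so it is a unit. In particular, the projection $\pi$ to the first coordinate is injective on $R_\ell$. Let $B_j=\pi(R_j)$. These sets increase with $j$ and contain $0$ and $1$, and $|B_0| \ge p^\gamma$. We claim that for $j<\ell$,
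\begin{equation}\label{eq:growth}
B_{j+1}=\F \qquad \text{or} \qquad |B_{j+1}| \ge |B_j|^2.
\end{equation}
Put $\tau=12^j\Lambda \ge \kappa$, and let
$$
Q=\left\{\frac{a-a'}{b-b'}: a,a',b,b' \in B_j,\ b \ne b'\right\}.
$$
Lift $a,a',b,b'$ to $R_j$. The numerator then costs at most $3\tau$, and the denominator is a unit whose inverse costs at most $5\tau$. So every element of $Q$ has a lift of cost at most $8\tau$. If $Q=\F$ we get $B_{j+1}=\F$. Otherwise, since $0 \in Q$ and $p$ is prime, there is $\xi \notin Q$ with $\xi-1 \in Q$. This $\xi$ has a lift of cost at most $9\tau$. So $B_j+\xi B_j \subset B_{j+1}$, the cost being at most $\tau+10\tau+\kappa \le 12\tau$. As $\xi \notin Q$, the map $(a,b) \mapsto a+\xi b$ is injective on $B_j^2$. This proves~\eqref{eq:growth}.

Since $\gamma2^\ell>1$, it follows that $B_\ell=\F$. So each $a \in \F$ has a unique lift $r_a \in R_\ell$. The element $r_a+1-r_{a+1}$ lies in $R_{\ell+1}$ and has first coordinate $0$, so it is $0$. As $r_0=0$, we get $r_a=(a,a)$ for every $a$. Thus $R_\ell$ consists of scalars, which contradicts $P \subset R_\ell$.
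\end{proof}

It remains to partition $\Gamma$. Let $\CC$ denote either $\D$ or $\D_\eta$. Call a nonempty set $A \subset \Gamma$ \emph{good} if $\nu_{A,y}$ is $(p/L)$-close to $\CC$ for all but a $3/L$ fraction of $y$.

\begin{lemma}\label{lem:partition}
Assume that every thin $W \subset \Gamma$ with $|W| \ge p^n/L$ has a good subset. Then $\phi_{f,g}$ is $L^{-1/2}$-close to $\CC$.
\end{lemma}

\begin{proof}
A set that is not thin also has a good subset. Indeed, it has a subset $A$ with $|A|>p^{n/2}$ on which $f$ is constant. Then $|\hat\nu_{A,y}(s,t)|=|\hat\nu_{A,y}(s,0)|$ for all $s,t,y$. By Lemma~\ref{lem:units}, $\Theta_A(y) \subset \{0\} \times \F$ for all but a $1/L$ fraction of $y$. So $A$ is good by Lemma~\ref{lem:harmless}.

We can therefore remove good sets from $\Gamma$, one at a time, until fewer than $p^n/L$ points remain. The distribution $\phi_{f,g}$ is the average of $\nu_{A,y}$, where $A$ is the part containing a uniform point of $\Gamma$, and $y$ is independent and uniform. As $\CC$ is convex, the distance from $\phi_{f,g}$ to $\CC$ is at most $(1+3+p)/L \le p^3/L \le L^{-1/2}$.
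\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\CC=\D_\eta$, $\gamma=\eta/3$ and $L=p^{\alpha n}$. Choose $\alpha>0$ so small, in terms of $\eta$, that $M^{20} \le p^n$ and
\begin{equation}\label{eq:budget1}
(12C_\gamma+4)\log M<\tfrac n2\log p.
\end{equation}
Assume that $n \ge 6/\alpha$, so that~\eqref{eq:standing} holds. Let $W \subset \Gamma$ be thin, with $|W| \ge p^n/L$. We find a good subset of $W$.

Suppose that $\Theta_W(y)$ contains a unit for less than a $1/L$ fraction of $y$. By Lemma~\ref{lem:units}, $\Theta_W(y) \subset \{0\} \times \F$ for all but a $3/L$ fraction of $y$. So $W$ itself is good by Lemma~\ref{lem:harmless}.

Otherwise, apply Lemma~\ref{lem:group} with $J=1$ and $\beta=1/L$ to get $A$ and $H$. By Lemmas~\ref{lem:units} and~\ref{lem:cost}, for all but a $3/L$ fraction of $y$,
\begin{equation}\label{eq:dichotomy}
\begin{array}{l}
\text{either $\Theta_A(y) \subset \{0\} \times \F$, or $\Theta_A(y)$ consists of units}\\
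\text{whose ratios all cost at most $12\log M$.}
\end{array}
\end{equation}
Fix such a $y$. Suppose that $\Theta_A(y)$ has at least $p^\gamma$ elements and does not lie in a line. Pick $\theta \in \Theta_A(y)$, and apply the second part of Lemma~\ref{lem:generate} to $P=\theta^{-1}\Theta_A(y)$, with $\Lambda=12\log M \ge \kappa$. We get a zero divisor of cost at most $12C_\gamma\log M$. By~\eqref{eq:budget1}, this contradicts the second part of Lemma~\ref{lem:cost}. So the first or the third case of Lemma~\ref{lem:harmless} applies to $\nu_{A,y}$, and $A$ is good.

By Lemma~\ref{lem:partition}, $\phi_{f,g}$ is $p^{-\alpha n/2}$-close to $\D_\eta$. The theorem follows with $c=\alpha/6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $\CC=\D$, $\alpha=1/(100C_1)$ and $C=4/\alpha^2$. Put
$$
q=\frac{n}{\log p} \ge C, \qquad m=\min(p,q), \qquad L=m^{\alpha n}, \qquad J=\lfloor \log(\alpha q) \rfloor, \qquad \beta=p^{-2}.
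$$
Since $m \ge 2$, we have $L \ge 2^{\alpha n}=p^{\alpha q}$. This gives $L \ge p^6$ and $\beta^{2^J} \ge L^{-2}$. Also $\log M \le 2C_1\alpha n\log p$, so~\eqref{eq:standing} holds. Finally $J \ge \log(\alpha q/2) \ge \frac12\log q$, so $J \ge 1$ and $J \ge \frac12\log m$.

Let $W \subset \Gamma$ be thin, with $|W| \ge p^n/L$. Suppose that for less than a $1/L$ fraction of $y$ there is a unit $\theta$ with $|\hat\nu_{W,y}(\theta)| \ge \beta$. By Lemma~\ref{lem:units}, for all but a $3/L$ fraction of $y$ one of two things happens. Either $\Theta_W(y) \subset \{0\} \times \F$, or $\Theta_W(y)$ consists of units whose coefficients are smaller than $p^{-2}$ in absolute value. In the latter case all nontrivial coefficients are at most $p^{-2}$ in absolute value, because $1/L \le p^{-2}$. So $W$ is good by the first two cases of Lemma~\ref{lem:harmless}.

Otherwise, Lemma~\ref{lem:group} gives $A$ and $H$ with
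$$
\kappa=C_1\left(1+\frac{\log L}{J}\right) \le C_1(1+2\alpha n) \le 3C_1\alpha n.
$$
As before, \eqref{eq:dichotomy} holds for all but a $3/L$ fraction of $y$. If for such a $y$ the set $\Theta_A(y)$ does not lie in a line, then some non-scalar costs at most $12\log M$. The first part of Lemma~\ref{lem:generate} and the second part of Lemma~\ref{lem:cost} then give
$$
\tfrac n2\log p \le 16\log M+3\kappa\log p \le 41C_1\alpha n\log p,
$$
which is false. So $\Theta_A(y)$ lies in a line, and $A$ is good by Lemma~\ref{lem:harmless}. Lemma~\ref{lem:partition} now gives $\epsilon(p,n) \le m^{-\alpha n/2}$.
\end{proof}

\section{Refuting the affine tampering conjecture, using a quadratic ring}\label{sec:lower}

We prove Theorem~\ref{thm:lower}. The adversaries will read their shares as vectors of small quadratic integers, and apply Galois conjugation. This confines $(U,V)$ to a set that contains only a small part of every line.

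For any $f$ and $g$ we have $\Pr[U=0]=1/p+p^{-n}(1-1/p)$, while the first marginal of every member of $\D$ is uniform. So $\epsilon(p,n) \ge \frac12p^{-n}$. This implies the second bound when $p<24n$, and we assume from now on that $p \ge 24n$.

One of $d=-1,2,-2$ is a square modulo $p$, since their product is $4$. Fix such a $d$, and $\iota \in \F$ with $\iota^2=d$. There are two ring homomorphisms
$$
\sigma_\pm:\Z[\sqrt d] \to \F, \qquad \sigma_\pm(a+b\sqrt d)=a \pm b\iota.
$$
Let $T=\lfloor \sqrt{p/(24n)} \rfloor \ge 1$ and $B=\{a+b\sqrt d: |a|,|b| \le T\}$. Both homomorphisms are injective on $B$. Indeed, if $a+b\sqrt d \in B-B$ lies in either kernel, then $p$ divides $a^2-db^2$. This integer has absolute value at most $12T^2<p$, so it is zero, and $a=b=0$.

Apply $\sigma_\pm$ to vectors coordinatewise, and define $f=g$ by
$$
f(\sigma_+(z))=\sigma_-(z) \ \text{ for } z \in B^n, \qquad f(x)=0 \ \text{ for } x \notin \sigma_+(B^n).
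$$
Let $\Omega=\{(a+b\iota,a-b\iota): a,b \in \Z,\ |a|,|b| \le p/8\}$, and consider the test function
$$
\psi(u,v)=\mathbf{1}_{v \ne 0}\left(\mathbf{1}_\Omega(u,v)-\tfrac12\right).
$$
It takes values in an interval of length $1$. So the theorem follows from the next two claims.

\begin{claim}
The expectation of $\psi$ under any affine distribution is at most $0$.
\end{claim}

\begin{proof}
On the line $v=0$ the function $\psi$ vanishes. On any other line $v=au+b$ we have $\Pr[v \ne 0] \ge 1-1/p$. Since $p$ is odd, at least one of $u+v$ and $u-v$ is uniform on the line. Each of these takes at most $p/4+1$ values on $\Omega$. So the expectation is at most $\frac14+\frac1p-\frac12(1-\frac1p)$, which is negative.
\end{proof}

\begin{claim}
The expectation of $\psi$ under $\phi_{f,g}$ is at least $\frac13(24n)^{-2n}$.
\end{claim}

\begin{proof}
Let $\mathcal{E}$ be the event that $X=\sigma_+(z)$ and $Y=\sigma_+(w)$ for some $z,w \in B^n$. Then
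$$
\Pr[\mathcal{E}]=\left(\frac{(2T+1)^2}{p}\right)^{2n} \ge (24n)^{-2n}.
$$
Off $\mathcal{E}$ we have $V=0$. On $\mathcal{E}$ we have $(U,V)=(\sigma_+(\zeta),\sigma_-(\zeta))$, where $\zeta=\sum_i z_iw_i$. Both coefficients of $\zeta$ have absolute value at most $3nT^2 \le p/8$, so $(U,V) \in \Omega$. Thus $\E[\psi(U,V)]=\frac12\Pr[V \ne 0]$.

Given $\mathcal{E}$, the coordinates of $f(X)$ and $g(Y)$ are independent and uniform on a set of size at least $9$. The first coordinate of $f(X)$ vanishes with probability at most $1/9$. If it does not, and all other coordinates are fixed, then at most one value of the first coordinate of $g(Y)$ gives $V=0$. So $\Pr[V \ne 0 \mid \mathcal{E}] \ge 7/9$, and the expectation is at least $\frac{7}{18}(24n)^{-2n}$.
\end{proof}

\section{Deducing the constant rate conjecture}\label{sec:code}

We prove Theorem~\ref{thm:code}. The reduction to affine maps follows~\cite{ADL}, and the only addition is the spread component. Let $c$ be the constant of Theorem~\ref{thm:main} for $\eta=1/2$, and let $n \ge n_0=\max(2,\lceil 3/c \rceil)$.

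Fix $f$ and $g$. Then $\phi_{f,g}$ is $p^{-3}$-close to a mixture that gives weight $w_{a,b}$ to the line $v=au+b$, and gives the remaining weight to a distribution whose atoms are at most $p^{-3/2}$. Consider the distribution that outputs ``same'' with probability $w_{1,0}$, outputs the decoding of the field element $b$ with probability $w_{0,b}$ for each $b$, and otherwise outputs $\bot$. It does not depend on the message.

For $u \in S$ we have $u \ne 0$, so $\Pr[U=u]=(1-p^{-n})/p$. Hence the conditional distribution of $V$ given $U=u$ is at $\ell_1$ distance $p^{-n}$ from $p\,\phi_{f,g}(u,\cdot)$. It follows that
$$
\sum_{v \in S} \Big|\Pr[V=v \mid U=u]-\sum_{a,b} w_{a,b}\mathbf{1}_{v=au+b}\Big| \le p^{-n}+2p^{-2}+\frac{|S|}{\sqrt p} \le \frac{3}{p^2}+\frac{|S|}{\sqrt p}.
$$
Now average over $u \in S_m$. If $a \ne 0$ and $(a,b) \ne (1,0)$, then at most two elements $u \in S$ have $au+b \in S$. So these lines together put mass at most $2/|S_m|$ on $S$. The remaining lines produce exactly the outputs other than $\bot$ of the distribution above, with ``same'' replaced by $m$.

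Thus the two distributions that we must compare differ, in $\ell_1$ over the outputs other than $\bot$, by at most $2/|S_m|+|S|/\sqrt p+3/p^2$. This also bounds their statistical distance, and proves the first statement of the theorem.

For the second statement we need an affine-evasive set of polynomial size. The following one is smaller than that of~\cite{Agg}, but is very easy to sample and to decode.

\begin{lemma}
Let $T \ge 2$ be an integer, let $B=16T^3$, and let $p>600T^{10}$. Then the $T$ residues $s(t)=t+Bt^2$, for $1 \le t \le T$, form an affine-evasive set.
\end{lemma}

\begin{proof}
The integers $s(t)$ are distinct and lie in $[1,17T^5]$. The case $a=0$ is trivial. Suppose that $a \ne 0$, and that $as(t_i)+b \equiv s(t_i')$ for three distinct $t_1,t_2,t_3$. Then $t_1',t_2',t_3'$ are distinct, and
$$
(s(t_1)-s(t_2))(s(t_1')-s(t_3')) \equiv (s(t_1)-s(t_3))(s(t_1')-s(t_2')) \pmod p.
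$$
Both sides have absolute value at most $289T^{10}<p/2$, so they are equal as integers.

Substitute $s(t)-s(t')=(t-t')(1+B(t+t'))$. The difference of the two sides becomes $c_0+c_1B+c_2B^2$, with integers satisfying $|c_0| \le 2T^2<B$ and $|c_1| \le 8T^3<B$. So $c_0=c_1=c_2=0$, and the identity holds with $B$ regarded as a variable. Comparing constant terms and linear factors, and using $t_2 \ne t_3$, we get
$$
(t_1-t_2)(t_1'-t_3')=(t_1-t_3)(t_1'-t_2'), \qquad t_1+t_j=t_1'+t_j' \quad (j=2,3).
$$
Let $\delta=t_1'-t_1$. Then $t_1'-t_j'=t_1-t_j+2\delta$, and the first equation reduces to $2\delta(t_3-t_2)=0$. So $t_i'=t_i$ for all $i$, and $(a,b)=(1,0)$.
\end{proof}

Given $k$, take $T=2^{2k}$ and a prime $p$ with $600T^{10}<p \le 1200T^{10}$. Split $\{1,\ldots,T\}$ into $2^k$ intervals of length $2^k$, and let the classes $S_m$ be their images under $s$. With $n=n_0$, codewords have $2n_0\lceil \log p \rceil=O(k)$ bits. The error is at most $2 \cdot 2^{-k}+T^{-4}+3p^{-2} \le 3 \cdot 2^{-k}$.

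To encode $m$, choose $t$ uniformly in the $m$-th interval, choose a uniform $X \ne 0$, and choose a uniform solution $Y$ of $\ip{X,Y}=s(t)$. To decode, compute the inner product as an integer $v \in [0,p)$, put $t=v \bmod B$, and output the interval containing $t$ if $1 \le t \le T$ and $v=s(t)$, and $\bot$ otherwise. Each procedure takes $O(1)$ arithmetic operations. This completes the proof of Theorem~\ref{thm:code}.

\end{document}
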